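# Quasi-normalizers of amenable subalgebras in free, $q$-deformed and twisted Araki–Woods algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every free Araki–Woods factor, the quasi-normalizer of a diffuse amenable subalgebra with expectation generates an amenable algebra. The same holds in all $q$-Araki–Woods factors, all tracial Bożejko–Speicher algebras and all twisted Araki–Woods algebras over finite-dimensional spaces, for twists of norm less than one. The last class also has the complete metric approximation property. The proof rests on a noncommutative form of north–south dynamics and does not use random matrices.

## 1. Introduction

### The algebras

Inner products are linear in the second variable. Let $H$ be a standard real subspace of a complex Hilbert space $\mathcal H$, with modular operator $\Delta_H$ and symplectic complement $H'$. Let $T=T^*\in B(\mathcal H\otimes\mathcal H)$ satisfy
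$$\|T\|<1,\qquad T_1T_2T_1=T_2T_1T_2,\qquad [T,\Delta_H^{it}\otimes\Delta_H^{it}]=0 .$$
For a permutation $\sigma$, let $T_\sigma$ be the product of the $T_i$ along a reduced word for $\sigma$. By Bożejko–Speicher [BS], $\Sigma_n=\sum_{\sigma\in S_n}T_\sigma$ is positive and invertible. Let $F_n$ be $\mathcal H^{\otimes n}$ with the inner product $\langle\cdot,\Sigma_n\cdot\rangle$, and let $\mathcal F=\bigoplus_{n\ge0}F_n$, with $F_0=\mathbb C\Omega$.

Let $\ell(\xi)$ and $r(\xi)$ be the left and right creation operators. Put $X(\xi)=\ell(\xi)+\ell(\xi)^*$ and $X'(\xi)=r(\xi)+r(\xi)^*$. The *twisted Araki–Woods algebra* is
$$M=\{X(\xi):\xi\in H\}''.$$
We always assume that $\Omega$ is separating for $M$. Correa da Silva and Lechner [CL] showed that this is equivalent to crossing symmetry of $T$, and that then
$$M'=\{X'(\eta):\eta\in H'\}'',\qquad \Delta^{it}=\bigoplus_n(\Delta_H^{it})^{\otimes n},\tag{1.1}$$
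where $\Delta$ is the modular operator of $\Omega$. We make one further assumption.

**(C)** For all $\xi,\zeta\in\mathcal H$, the operator $T_{\xi,\zeta}:\theta\mapsto(\langle\xi|\otimes1)T(\zeta\otimes\theta)$ on $\mathcal H$ is compact.

This holds in the following cases.

- $T=q\cdot\mathrm{flip}$ with $-1<q<1$, and $H$ is arbitrary. Here $T_{\xi,\zeta}=q|\zeta\rangle\langle\xi|$. These are all the $q$-Araki–Woods algebras, and $q=0$ gives all the free Araki–Woods factors $\Gamma(H_{\mathbb R},U_t)''$. The mixed $q_{ij}$-flips satisfy (C) for the same reason.
- $\Delta_H$ is bounded and $T$ is arbitrary (Remark 2.5). This includes $\dim\mathcal H<\infty$ and the tracial Yang–Baxter algebras of [BS] in any dimension.

### Previous results

A subalgebra is *with expectation* if it is the range of a faithful normal conditional expectation. The *stable normalizer* and the *quasi-normalizer* of $Q\subset M$ are
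$$s\mathcal N_M(Q)=\{x\in M: xQx^*\subset Q,\ x^*Qx\subset Q\},$$
$$\mathcal{QN}_M(Q)=\Big\{x\in M: Qx\subset\sum_i b_iQ\text{ and } xQ\subset\sum_i Qb_i\text{ for some } b_1,\dots,b_m\in M\Big\}.$$
For an irreducible subfactor, the first detects only subbimodules of index one. The second detects all subbimodules of finite index.

Building on Ozawa–Popa [OP], Houdayer and Ricard [HR] proved that free Araki–Woods factors have the complete metric approximation property (c.m.a.p.). They deduced that diffuse nonamenable subalgebras with expectation have no Cartan subalgebra. The strongest later results that I know of are these.

1. *Stable normalizers.* Let $Q$ be diffuse, amenable and with expectation. Boutonnet, Houdayer and Vaes [BHV] proved that $s\mathcal N_M(Q)''$ is amenable in free Araki–Woods factors. After partial results in [Av, DP, DT], Isono [Is] proved this in all $q$-Araki–Woods factors.
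2. *Quasi-normalizers.* In free group factors, amenability of $\mathcal{QN}_M(Q)''$ follows from the random matrix solution of the Peterson–Thom conjecture [Ha, HJK]. Hayes, Jekel, Kunnawalkam Elayavalli and Nelson [HJKN] extended this under an entropy hypothesis on the continuous core. It holds for certain free Araki–Woods factors, such as those where $U$ is contained in a multiple of the regular representation.
3. *General twists.* If $\dim\mathcal H<\infty$ and $\|T\|$ is small enough, then $M$ is a free Araki–Woods algebra [Ya].
4. *Approximation.* The c.m.a.p. holds for $q$- and mixed $q$-Araki–Woods factors [ABW, Mix]. The $C^*$-algebra $\mathcal T=C^*(1,\ell(\xi):\xi\in\mathcal H)$ is nuclear for the $q$-flip in finite dimensions [Ku].

### New results

Call $x\in M$ *$Q$-finite* if there are projections $p_n\in M$, tending strongly to $1$, such that each $p_nQx$ lies in a finite sum $\sum_i b_iQ$ with $b_i\in M$.

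**Theorem A.** *Assume (C). Let $Q\subset M$ be a diffuse amenable subalgebra with expectation. Then $\mathcal{QN}_M(Q)''$ and $s\mathcal N_M(Q)''$ are amenable.*

*More generally, let $Q\subset P\subset M$ with $P$ with expectation. If the $Q$-finite elements of $P$ span a $\sigma$-weakly dense subspace of $P$, then $P$ is amenable.*

Thus a nonamenable subalgebra with expectation of $M$ contains no *quasi-regular* diffuse amenable subalgebra with expectation. The absence of Cartan subalgebras in [HR] is a special case.

**Theorem B.** *Assume (C). Then $\mathcal T$ is nuclear. If $\dim\mathcal H<\infty$, then $M$ has the c.m.a.p.*

To my knowledge, the quasi-normalizer statement is new already for free Araki–Woods factors with general $U$, for instance with singular continuous spectrum. It is also new for $q$-Gaussian and $q$-Araki–Woods factors with general $q$. For general twists, even the absence of Cartan subalgebras is new, as is Theorem B. Where the random matrix method applies it gives further conclusions, notably the Peterson–Thom property, which are not claimed here.

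### Method

A probability measure on the boundary of a free group that is invariant under an infinite subgroup cannot have uniformly small atoms. This follows from north–south dynamics (compare Adams [Ad]). Proposition 4.2 is an analogue for states on $\mathcal T\rtimes\mathbb R$. The dynamics is encoded in an asymptotic Cotlar identity, modelled on the identity of Mei and Ricard for free Hilbert transforms [MR]. The use of central states on a nuclear boundary algebra follows Boutonnet–Carderi [BC]; see also [DP].

Standard facts on nuclearity and injectivity are in [BO].

## 2. Normal ordering

From now on $q\in(0,1)$ is a number with $\|T\|\le q$. Put
$$\kappa=\prod_{j\ge1}(1-q^j)^{-1},\qquad \kappa'=\kappa\sum_{j\ge0}q^{j(j-1)/2}.$$
Let $E_n$ be the projection onto $F_n$, and let $N=\sum_n nE_n$.

Let $m_{k,l}:F_k\otimes F_l\to F_{k+l}$ be concatenation. For a $k$-subset $I\subset\{1,\dots,k+l\}$, let $\sigma_I$ be the shuffle moving the letters in positions $I$ to the front. Put $R_{k,l}=\sum_I T_{\sigma_I}$. Since $\Sigma_{k+l}=(\Sigma_k\otimes\Sigma_l)R_{k,l}$, we have $m_{k,l}^*=R_{k,l}$. Hence $\|m_{k,l}\|^2$ is the spectral radius of $R_{k,l}$, which is at most $\sum_Iq^{|\sigma_I|}\le\kappa$.

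Put $c_k=T_1\cdots T_k$ and $c_0=1$. The braid relation gives $c_k(\Sigma_k\otimes1)=(1\otimes\Sigma_k)c_k$. So $c_k:F_k\otimes\mathcal H\to\mathcal H\otimes F_k$ has norm at most $q^k$. Define
$$\gamma_k^\xi=(\langle\xi|\otimes1)c_k:F_k\otimes\mathcal H\to F_k,\qquad\|\gamma_k^\xi\|\le q^k\|\xi\|.$$
On $F_n$ we have $\ell(\xi)^*=(\langle\xi|\otimes1)\sum_{i<n}c_i$. Splitting this sum at $i=k$ gives
$$\ell(\xi)^*m_{k,j}=m_{k-1,j}(\ell(\xi)^*\otimes1)+m_{k,j-1}(\gamma_k^\xi\otimes1)(1\otimes m_{1,j-1}^*).\tag{2.1}$$
Terms with a negative index are zero.

Consider formal matrices $y=(y^{kl})$ with $y^{kl}\in B(F_l,F_k)$. A bounded operator $y$ is identified with the matrix $(E_kyE_l)$. The product
$$(y*z)^{kl}=\sum_{a\le k,\ b\le l}m_{a,k-a}\,(y^{ab}\otimes z^{k-a,l-b})\,m_{b,l-b}^*$$
is associative with unit $E_0$. For $b\in B(F_l,F_k)$ put
$$W(b)=b*1=\bigoplus_j m_{k,j}(b\otimes1)m_{l,j}^* .$$
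The map $W$ is normal, $\|W(b)\|\le\kappa\|b\|$ and $W(b)^*=W(b^*)$. Rank-one operators built from elementary tensors give the normally ordered monomials $\ell(\xi_1)\cdots\ell(\xi_k)\ell(\zeta_l)^*\cdots\ell(\zeta_1)^*$.

**Lemma 2.1.** *Every $y\in B(\mathcal F)$ has a unique expansion as a formal matrix, $y=\sum_{k,l}W(y_{kl})$, with $y_{kl}\in B(F_l,F_k)$. The maps $y\mapsto y_{kl}$ are normal, with completely bounded norm at most $\kappa'$. For $0<s<1$,*
$$\Phi_s(y)=\sum_{k,l}s^{k+l}W(y_{kl})$$
*defines a normal unital completely positive (u.c.p.) map on $B(\mathcal F)$.*

*Proof.* Let $w_j=T_\sigma$, where $\sigma$ reverses $j$ letters. It is self-adjoint and commutes with $\Sigma_j$. So it is self-adjoint on $F_j$, with norm at most $q^{j(j-1)/2}$. Put $S=\bigoplus_j(-1)^jw_j$ and $Z_t=(t^NS)*1$.

For $I=\{i_1<\dots<i_j\}$, both $c_{i_j-1}\cdots c_{i_1-1}$ and $(w_j\otimes1)T_{\sigma_I}$ move the letters of $I$ to the front in reverse order. In both, each pair of letters crosses at most once. They are therefore equal, and we obtain the braided binomial formula
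$$Z_t|_{F_n}=\sum_j(-t)^j(w_j\otimes1)R_{j,n-j}=(1-tc_{n-1})\cdots(1-tc_1)(1-tc_0).$$
At $t=1$ this gives $S*1=E_0$. The matrix $1=E_0+E_1+\cdots$ is invertible for $*$ by a formal geometric series, so also $1*S=E_0$. Hence the unique coefficients are $y_{kl}=(y*S)^{kl}$. This formula gives normality and the bound.

For $0\le t<1$, the operator $Z_t|_{F_n}$ is self-adjoint and invertible. It is continuous in $t$ and equals $1$ at $t=0$, so it is positive. Define $V:\mathcal F\to\mathcal F\otimes\mathcal F$ by
$$V|_{F_n}=\bigoplus_k(s^k\otimes Z_{s^2}^{1/2})\,m_{k,n-k}^* .$$
Then $V^*V=s^{2N}*(s^{2N}S)*1=1$, and
$$V^*(y\otimes1)V=(s^Nys^N)*(s^NSs^N)*1=\big(s^N(y*S)s^N\big)*1=\Phi_s(y).\qquad\square$$

Associativity of concatenation and (2.1) give, for $b\in B(F_l,F_k)$,
$$\ell(\xi)W(b)=W(\ell(\xi)b),\qquad \ell(\xi)^*W(b)=W(\ell(\xi)^*b)+W\big(\gamma_k^\xi(b\otimes1)m_{l,1}^*\big).\tag{2.2}$$
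In particular, $\ell(\xi)^*\ell(\zeta)=\langle\xi,\zeta\rangle+W(T_{\xi,\zeta})$.

Let $\mathcal W_d$ be the span of the $W(b)$ with $b\in B(F_l,F_k)$ compact and $k+l\le d$. By Lemma 2.1 it is the norm-closed span of the normally ordered monomials of length at most $d$. Put $\mathcal W=\bigcup_d\mathcal W_d$.

**Lemma 2.2.** *$\mathcal W_d\mathcal W_{d'}\subset\mathcal W_{d+d'}$. Hence $\mathcal W$ is a dense $*$-subalgebra of $\mathcal T$.*

*Proof.* It suffices to show $\ell(\xi)^*\mathcal W_d\subset\mathcal W_{d+1}$. We use induction on $d$. Only monomials $\ell(\zeta)w$ with $w\in\mathcal W_{d-1}$ need attention. By (C), $\ell(\xi)^*\ell(\zeta)-\langle\xi,\zeta\rangle$ is a norm limit of sums of operators $\ell(\theta)\ell(\theta')^*$. By induction, $\ell(\theta)\ell(\theta')^*w\in\mathcal W_{d+1}$. $\square$

**Proposition 2.3.** *$\mathcal T$ is nuclear.*

*Proof.* Define $\widehat{\mathcal W}_d$ like $\mathcal W_d$, but with arbitrary bounded $b$. It is the $\sigma$-weak closure of $\mathcal W_d$, so $\widehat{\mathcal W}_d\widehat{\mathcal W}_{d'}\subset\widehat{\mathcal W}_{d+d'}$.

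Each map $W:K(F_l,F_k)\to\mathcal T$ extends to a weak\*-continuous map $B(F_l,F_k)\to\mathcal T^{**}$ of the same norm. Together these define a map $\pi:\bigcup_d\widehat{\mathcal W}_d\to\mathcal T^{**}$ extending the inclusion of $\mathcal W$. On $\widehat{\mathcal W}_d$ it is weak\*-continuous with norm at most $\kappa\kappa'(d+1)^2$. By separate weak\*-continuity of multiplication, $\pi$ is a $*$-homomorphism.

For $y\in\widehat{\mathcal W}_d$,
$$\|\pi(y)\|^{2n}=\|\pi((y^*y)^n)\|\le\kappa\kappa'(2nd+1)^2\|y\|^{2n}.$$
Letting $n\to\infty$ shows that $\pi$ is contractive. So $\pi$ extends to the norm closure of its domain, which contains $\Phi_s(B(\mathcal F))$.

The u.c.p. map $\pi\Phi_s:B(\mathcal F)\to\mathcal T^{**}$ is a uniformly convergent sum of normal maps, hence is normal. Also $\pi\Phi_s(y)\to y$ in norm as $s\to1$, for $y\in\mathcal T$. The inclusion $\mathcal T\to\mathcal T^{**}$ is therefore a point-weak\* limit of the maps $y\mapsto\pi\Phi_s(pyp)$, with $p$ a finite-rank projection. These factor through matrix algebras by completely positive contractions. So every representation of $\mathcal T$ is weakly nuclear, and $\mathcal T$ is nuclear. $\square$

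Put $M_0=M\cap\mathcal W$. It is a $\sigma$-weakly dense unital $*$-subalgebra of $M$.

**Lemma 2.4.** *An element $x\in\mathcal W$ lies in $M$ if and only if*
$$x_{k,l+1}\,r(\eta)=r(\eta)^*x_{k+1,l}\quad\text{on }F_l,\quad\text{for all }k,l\ge0\text{ and }\eta\in H'.\tag{2.3}$$

*Proof.* Sorting shuffles according to whether they move the last letter into the front block gives
$$R_{l+1,j}=R_{l+1,j-1}\otimes1+(1_l\otimes c_j)(R_{l,j}\otimes1).$$
Define $C_\eta:F_j\to\mathcal H\otimes F_j$ by $C_\eta v=c_j(v\otimes\eta)$. Let $b\in B(F_{l+1},F_k)$ and $b'\in B(F_l,F_{k+1})$. The shuffle identity and its adjoint give, on $F_{l+j}$,
$$[W(b),r(\eta)]-[r(\eta)^*,W(b')]=m_{k,j}\,Y\,m_{l,j}^*,\tag{2.4}$$
where
$$Y=(b\,m_{l,1}\otimes1)(1\otimes C_\eta)-(1\otimes C_\eta^*)(m_{k,1}^*b'\otimes1):\ F_l\otimes F_j\to F_k\otimes F_j .$$
The left side of (2.4) vanishes on $F_n$ for $n<l$. The commutator $[x,X'(\eta)]$ is the sum over $k,l$ of these left sides, with $b=x_{k,l+1}$ and $b'=x_{k+1,l}$.

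Assume (2.3), and fix $u\in F_l$ and $v\in F_k$. Define $\theta,\theta'\in\mathcal H$ by
$$\langle\theta',w\rangle=\langle v,b\,r(w)u\rangle,\qquad\langle w,\theta\rangle=\langle v,r(w)^*b'u\rangle\qquad(w\in\mathcal H).$$
Then
$$(\langle v|\otimes1)Y(|u\rangle\otimes1)=(\langle\theta'|\otimes1)C_\eta-C_\eta^*(|\theta\rangle\otimes1).$$
By the case $k=l=0$ of (2.4), this is the restriction of $[\ell(\theta)+\ell(\theta')^*,X'(\eta)]$ to $F_j$.

By (2.3), $\langle\theta',w\rangle=\langle w,\theta\rangle$ for $w\in H'$. So $h_1=(\theta+\theta')/2$ and $h_2=(\theta-\theta')/2i$ lie in $H''=H$. Then $\ell(\theta)+\ell(\theta')^*=X(h_1)+iX(h_2)$ commutes with $X'(\eta)$ for $\eta\in H'$. Thus $Y=0$, and $x\in M$ by (1.1).

Conversely, let $0\ne x\in M_0$, and let $x_n=\sum_{k+l=n}W(x_{kl})$ be its lowest nonzero homogeneous part. Then $E_kxE_l$ is zero for $k+l<n$ and equals $x_{kl}$ for $k+l=n$. For $k+l=n-1$, the equation $E_k[x,X'(\eta)]E_l=0$ is therefore (2.3). So $x_n$ satisfies (2.3) and lies in $M$. Subtract it and repeat. $\square$

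**Proof of Theorem B.** Nuclearity is Proposition 2.3. The map $\Pi_n(y)=\sum_{k+l=n}W(y_{kl})$ is normal, with $\|\Pi_n\|_{cb}\le\kappa\kappa'(n+1)$. It preserves $M_0$ by Lemma 2.4, so it preserves $M$. Hence $\Phi_s=\sum_ns^n\Pi_n$ preserves both $M_0$ and $M$. Since $\Phi_s(x)\Omega=s^Nx\Omega$, we have $\Phi_s(x)\to x$ $*$-strongly for $x\in M$ as $s\to1$.

If $\dim\mathcal H<\infty$, each $\Pi_n$ has finite rank. So the u.c.p. map $\Phi_s$ is a limit in cb norm of normal finite-rank maps. Normalizing them gives the c.m.a.p.; this is Haagerup's truncation argument, as in [HR]. $\square$

**Remark 2.5.** Condition (C) is automatic when $\Delta_H$ is bounded. Let $\xi,\zeta\in H$ and $\eta\in H'$. The $F_1$-component of $X(\xi)X(\zeta)\eta=X'(\eta)X(\xi)X(\zeta)\Omega$ reads
$$T_{\xi,\zeta}\eta=(1\otimes\langle\eta|)(1+T)(\xi\otimes\zeta)-\langle\zeta,\eta\rangle\xi .$$
So $T_{\xi,\zeta}$ is compact on $H'$. Boundedness of $\Delta_H$ makes $\mathcal H=H'\oplus iH'$ a topological direct sum, so $T_{\xi,\zeta}$ is compact. Sesquilinearity gives all $\xi,\zeta$.

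## 3. A Cotlar identity and long unitaries

Fix $\xi,\zeta\in H$. By (2.2), on $\mathcal W$ left multiplication by $\ell(\xi)^*$ equals $D+d$, and right multiplication by $\ell(\zeta)$ equals $D'+d'$. Here, for $b\in K(F_l,F_k)$,
$$DW(b)=W(\ell(\xi)^*b),\qquad dW(b)=W\big(\gamma_k^\xi(b\otimes1)m_{l,1}^*\big),$$
$$D'W(b)=W(b\,\ell(\zeta)),\qquad d'W(b)=W\big(m_{k,1}(b\otimes1)(\gamma_l^\zeta)^*\big).$$
Since $\ell(\xi)^*$ commutes with $r(\eta)^*$, the map $D$ preserves (2.3). So $DM_0\subset M_0$. Also $(Dx)\Omega=\ell(\xi)^*x\Omega$.

Let $\mathcal T_0$ be the unital $*$-algebra generated by $\{\ell(\xi):\xi\in H\}$. It is dense in $\mathcal T$. As an algebra it is generated by the $X(\xi)$ and $\ell(\xi)^*$, so it preserves $M_0\Omega$. For $f,h\in\mathcal T_0$ and $x\in M_0$ we can thus define $f\cdot x$ and $x\cdot h$ in $M_0$ by
$$(f\cdot x)\Omega=fx\Omega,\qquad x\cdot h=(h^*\cdot x^*)^* .$$
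These are a left action and a right action. On generators,
$$X(\xi)\cdot x=X(\xi)x,\quad \ell(\xi)^*\cdot x=Dx,\quad x\cdot X(\zeta)=xX(\zeta),\quad x\cdot\ell(\zeta)=D'x .$$
Put $\partial_f(x)=fx-f\cdot x\in\mathcal W$. For $t\in\{q,1\}$ and $y\in\mathcal W$, put
$$\|y\|_{(t)}=\sum_{k,l}t^{k+l}\|y_{kl}\| .$$

**Lemma 3.1 (Cotlar identity).** *For $f,h\in\mathcal T_0$ there is a constant $C$ such that*
$$\|\partial_f(x)\,h-\partial_f(x\cdot h)\|\le C\|x\|_{(q)}\qquad(x\in M_0).$$
*One constant works for all the pairs $(\Delta^{it}f\Delta^{-it},h)$, $t\in\mathbb R$.*

*Proof.* Call a linear map between subspaces of $\mathcal W$ *tame* if it is bounded for each of the two norms. Call it *small* if it is bounded from $\|\cdot\|_{(q)}$ to $\|\cdot\|_{(1)}$. A composition of a tame map and a small map, in either order, is small.

The maps $D,d,D',d'$ are tame. So are multiplication by elements of $\mathcal T_0$ on either side, and both actions.

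The map $d'd$ is small, because $d$ contributes a factor $q^k$ and $d'$ a factor $q^{l+1}$. By (2.1) with $j=1$,
$$[D,d']W(b)=W\big(\gamma_k^\xi(b\otimes1)(\gamma_l^\zeta)^*\big),$$
so $[D,d']$ is small. Taking adjoints, $[D',d]$ is small. Finally, $D$ commutes with $D'$ and with right multiplication by $\ell(\zeta)^*$.

Define
$$\mathfrak D_{f,h}(x)=\partial_f(x)h-\partial_f(x\cdot h),\qquad \mathfrak C_{f,h}(x)=f\cdot(x\cdot h)-(f\cdot x)\cdot h .$$
We show that both maps are small. For generators:

- If $f=X(\xi)$ and $h=X(\zeta)$, both vanish.
- If $f=\ell(\xi)^*$ and $h=X(\zeta)$, both equal $[D,d']$.
- If $f=X(\xi)$ and $h=\ell(\zeta)$, then $\mathfrak D_{f,h}=0$ and $\mathfrak C_{f,h}=[d,D']$.
- If $f=\ell(\xi)^*$ and $h=\ell(\zeta)$, then $\mathfrak C_{f,h}=0$ and $\mathfrak D_{f,h}=d'd+[D',d]$.

The Leibniz rule for commutators shows that every $\mathfrak C_{f,h}$ is small. The identities
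$$\mathfrak D_{fg,h}(x)=f\,\mathfrak D_{g,h}(x)+\mathfrak D_{f,h}(g\cdot x)-\partial_f(\mathfrak C_{g,h}(x)),$$
$$\mathfrak D_{f,hh'}(x)=\mathfrak D_{f,h}(x)h'+\mathfrak D_{f,h'}(x\cdot h)$$
then show that every $\mathfrak D_{f,h}$ is small. Since $\|y\|\le\kappa\|y\|_{(1)}$, the estimate follows.

For monomials, all the constants depend only on the lengths and on the norms of the vectors involved. This gives the uniformity in $t$. $\square$

The next lemma provides unitaries on which the error in Lemma 3.1 is negligible.

**Lemma 3.2.** *Let $\psi$ be a faithful normal state on $M$, and let $A$ be a diffuse abelian subalgebra of its centralizer. There are sequences $a_\nu\in\mathcal U(A)$ and $w_\nu\in M_0$ with*
$$\|w_\nu\|\le2,\qquad\|w_\nu\|_{(q)}\to0,\qquad\|(w_\nu-a_\nu)^*\Omega\|\to0 .$$

*Proof.* Average the vector states of $a^*\Omega$, $a\in\mathcal U(A)$, with an invariant mean. This gives an $A$-central state $\omega$ on $B(\mathcal F)$.

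The restriction $\omega|_M$ is normal. Indeed, the vacuum state on $M$ is a norm limit of states dominated by multiples of $\psi$, and averaging preserves such a domination.

We claim that $\omega(E_n)=0$ for all $n$. The vacuum is cyclic for $\mathcal T$ and spans the joint kernel of the $\ell(\theta)^*$, so $\mathcal T''=B(\mathcal F)$. Let $\operatorname{Tr}(\rho\,\cdot)$ be the part of $\omega|_{\mathcal T}$ that is normal in this representation.

Given $a\in\mathcal U(A)$, choose a bounded net $y_i\in M_0$ converging $*$-strongly to $a$. Normality of $\omega|_M$ gives $\|[y_i,\omega]\|\to0$. Taking the normal part is a contractive $\mathcal T$-bimodule map on $\mathcal T^*$, so $\|[y_i,\rho]\|_1\to0$. Thus the trace-class operator $\rho$ commutes with the diffuse algebra $A$, and $\rho=0$.

Let $(\varpi,L)$ be the GNS representation of $\omega$, and put $L_n=\varpi(E_n)L$. Let $L'$ be the closed $\mathcal T$-invariant subspace generated by the vectors killed by all $\varpi(\ell(\theta))^*$. By Lemma 2.2, each such unit vector induces the vacuum state on $\mathcal T$. So $\mathcal T$ acts on $L'$ as a multiple of the Fock representation. As $\rho=0$, the cyclic vector is orthogonal to $L'$.

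A vector in $L_n$ orthogonal to all $\varpi(\ell(\theta))L_{n-1}$ is killed by all $\varpi(\ell(\theta))^*$. By induction, $L_n\subset L'$ for every $n$. This proves the claim.

By the claim there are $a_\nu\in\mathcal U(A)$ with $\|\sum_{n\le\nu}E_na_\nu^*\Omega\|\le1/\nu$. By Kaplansky's theorem there are contractions $y_\nu\in M_0$ with $\|(y_\nu-a_\nu)^*\Omega\|\le1/\nu$. For $\nu\ge2$ put
$$s_\nu=1-\nu^{-1/2},\qquad w_\nu=y_\nu-\Phi_{s_\nu}(y_\nu).$$
Then $\|w_\nu\|\le2$, and $\|\Phi_{s_\nu}(y_\nu)^*\Omega\|\le2/\nu+s_\nu^\nu\to0$. Also
$$\|w_\nu\|_{(q)}\le\kappa'\sum_{k,l}q^{k+l}(1-s_\nu^{k+l})\to0.\qquad\square$$

## 4. Central states on the boundary algebra

In this section $A$, $a_\nu$ and $w_\nu$ are as in Lemma 3.2.

### The continuous core

The action $\sigma_t=\operatorname{Ad}\Delta^{it}$ is point-norm continuous on $\mathcal T$ and preserves $\mathcal T_0$ and $M_0$. Let $\mathcal M=M\rtimes_\sigma\mathbb R$ be the continuous core, with canonical unitaries $\lambda(t)$ and trace $\operatorname{Tr}$. Put $\mathcal L=\lambda(\mathbb R)''$ and $L^2=L^2(\mathcal M,\operatorname{Tr})$, with conjugation $Jy=y^*$.

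The map $xc\mapsto x\Omega\otimes c$, for $x\in M$ and $c\in L^2(\mathcal L)$, identifies $L^2$ with $\mathcal F\otimes L^2(\mathcal L)$. Then $x$ acts as $x\otimes1$ and $\lambda(t)$ as $\Delta^{it}\otimes\lambda(t)$. Let $f\in\mathcal T$ act as $f\otimes1$. By Fell absorption, this gives a faithful representation on $L^2$ of the $C^*$-algebra
$$\mathcal B=\mathcal T\rtimes_\sigma\mathbb R,$$
which is nuclear by Proposition 2.3. It commutes with the right action of $\mathcal L$. The subalgebra $\mathcal A=\overline{M_0}\rtimes_\sigma\mathbb R$ of $\mathcal B$ is $\sigma$-weakly dense in $\mathcal M$.

Let $\mathcal B_0=\operatorname{span}\{\lambda(t)f:t\in\mathbb R,\ f\in\mathcal T_0\}$. It is a unital $*$-algebra of multipliers of $\mathcal B$.

For $f,h\in\mathcal B_0$ and $y\in L^2$, let $f\cdot y$ be the result of applying the operator $f$ to the *vector* $y$, and let $y\cdot h=J(h^*\cdot Jy)$. If $y$ and $f\cdot y$ both lie in $\mathcal A\cap L^2$, put
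$$\partial_f(y)=fy-f\cdot y\in\mathcal B,$$
where $fy$ is the product of *operators*.

A *cutoff* is an element $\chi=\int g(t)\lambda(t)\,dt$ with $g\in L^1(\mathbb R)$, $0\le\chi\le1$ and $\chi\in L^2$. There are cutoffs tending strongly to $1$.

**Lemma 4.1.** *Let $\chi$ be a cutoff. Put $x_\nu=\chi w_\nu$ and $\beta=2\|\chi\|_2$. Then*
$$\|x_\nu\|\le2,\qquad\|x_\nu\|_2\le\beta,\qquad\|x_\nu-\chi a_\nu\|_2\to0.$$
*For all $f,h\in\mathcal B_0$ we have $f\cdot(x_\nu\cdot h)\in\mathcal A$ and*
$$\|\partial_f(x_\nu)h-\partial_f(x_\nu\cdot h)\|\to0.\tag{4.1}$$

*Proof.* The two bounds are clear, and $\|x_\nu-\chi a_\nu\|_2=\|(w_\nu-a_\nu)^*\Omega\|\,\|\chi\|_2$.

By bilinearity, take $f=\lambda(t_1)f_0$ and $h=h_0\lambda(t_2)$ with $f_0,h_0\in\mathcal T_0$. Write $f_t=\sigma_{-t}(f_0)$. For $w\in M_0$ and $c\in L^2(\mathcal L)$ we have $f_0\cdot(wc)=(f_0\cdot w)c$. Hence
$$(\chi w)\cdot h=\chi\,(w\cdot h_0)\lambda(t_2),\qquad f\cdot\big(\chi w\lambda(t_2)\big)=\int g(t)\,\lambda(t_1+t)\,(f_t\cdot w)\,\lambda(t_2)\,dt .$$
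The second formula is checked by multiplying on the right by finite-trace projections of $\mathcal L$. Its right side lies in $\mathcal A$, since $t\mapsto f_t\cdot w$ is bounded and norm continuous.

The operator in (4.1) therefore equals
$$\int g(t)\,\lambda(t_1+t)\big[\partial_{f_t}(w_\nu)h_0-\partial_{f_t}(w_\nu\cdot h_0)\big]\lambda(t_2)\,dt .$$
By Lemma 3.1, its norm is at most $C\|g\|_1\|w_\nu\|_{(q)}\to0$. $\square$

### Spread states

Let $\mathcal N=\mathcal B^{**}$. It is injective, and $\mathcal B_0$ is $\sigma$-weakly dense in it. Let $z$ be the central projection of $\mathcal A^{**}\subset\mathcal N$ supporting the representation of $\mathcal A$ on $L^2$. There is a normal embedding
$$j:\mathcal M\to z\mathcal Nz,\qquad j(y)=yz\quad(y\in\mathcal A).$$
Represent $\mathcal N$ in standard form on $K$, with conjugation $J_{\mathcal N}$. Let $\eta_\omega$ be the vector in the positive cone representing $\omega\in\mathcal N_*^+$. We will use the Powers–Størmer inequality $\|\eta_\omega-\eta_{\omega'}\|^2\le\|\omega-\omega'\|$.

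Fix a nonzero finite-trace projection $e\in A'\cap\mathcal M$, and scale the trace so that $\operatorname{Tr}(e)=1$. Let $\mathcal S$ be the set of normal states $\omega$ on $\mathcal N$ with
$$\omega(j(y))=\operatorname{Tr}(ey)\qquad(y\in\mathcal M).$$
For such a state, $z\eta_\omega=\eta_\omega$ and $\|j(y)\eta_\omega\|=\|ye\|_2$.

For $a\in\mathcal U(A)$, conjugation by the unitary $\tilde a=j(a)+1-z$ preserves $\mathcal S$. We call the common fixed points *$A$-central*.

**Definition.** A state is *$\varepsilon$-spread* if it is a finite convex combination $\sum_it_i\omega_i$ of states in $\mathcal S$ for which there are $g_i\in\mathcal N$ with
$$\sum_it_i\,g_ig_i^*\le\varepsilon^2,\qquad\sum_it_i\|(1-g_i)\eta_{\omega_i}\|^2<\varepsilon^2.\tag{4.2}$$
Let $\mathcal D_\varepsilon$ be the norm closure of the set of $\varepsilon$-spread states.

The set $\mathcal D_\varepsilon$ is convex and $\mathcal U(A)$-invariant, and it shrinks as $\varepsilon$ decreases.

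**Proposition 4.2.** *For some $\varepsilon>0$, the set $\mathcal D_\varepsilon$ contains no $A$-central state.*

*Proof.* We begin with two observations on an $\varepsilon$-spread state $\omega=\sum t_i\omega_i$. Write $\eta_i=\eta_{\omega_i}$.

First, by Kaplansky's theorem for the row $(\sqrt{t_i}\,g_i)_i$, we may take $g_i\in\mathcal B_0$. Then (4.2) gives, for $x\in L^2$,
$$\sum_it_i\|g_i^*\cdot x\|_2^2\le\varepsilon^2\|x\|_2^2,\qquad\sum_it_i\|x\cdot g_i\|_2^2\le\varepsilon^2\|x\|_2^2.\tag{4.3}$$

Second, the vectors $\eta_\omega$ and $\bigoplus_i\sqrt{t_i}\,\eta_i$ induce the same state on $\mathcal N$. So there are $V_i\in\mathcal N'$ with
$$\sum_iV_iV_i^*\le1,\qquad\eta_\omega=\sum_i\sqrt{t_i}\,V_i\eta_i.\tag{4.4}$$

Call $\zeta\in K$ *bounded* if $\|\zeta\|\le1$ and $\|y\zeta\|\le\|y\|_2$ for all $y\in\mathcal A\cap L^2$. The vectors $\eta_\omega$ with $\omega\in\mathcal S$ are bounded. So are their images under contractions of $\mathcal N'$.

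Given $\delta>0$, choose a cutoff with $\|\chi e-e\|_2\le\delta$. Let $x_\nu$ and $\beta$ be as in Lemma 4.1. Since $a_\nu$ commutes with $e$,
$$\|x_\nu\eta_\omega-\tilde a_\nu\eta_\omega\|=\|(x_\nu-a_\nu)e\|_2\le\delta+o(1)\qquad(\omega\in\mathcal S).\tag{4.5}$$

**Step 1.** *For $\omega\in\mathcal D_\varepsilon$ and $f\in\mathcal B_0$,*
$$\limsup_\nu\ \sup_{\zeta\text{ bounded}}|\langle\zeta,\partial_f(x_\nu)\eta_\omega\rangle|\le(3\beta+2)\,\varepsilon\|f\|.\tag{4.6}$$

For bounded $\zeta$, the definition of $\partial_f$ gives
$$\|\partial_f(x_\nu)^*\zeta\|\le(2+\beta)\|f\|,\qquad\|\partial_f(x_\nu\cdot h)\zeta\|\le2\|f\|\,\|x_\nu\cdot h\|_2\quad(h\in\mathcal B_0).\tag{4.7}$$
By the first inequality, it suffices to treat an $\varepsilon$-spread $\omega$. By (4.4), and (4.1) with $h=g_i$,
$$\partial_f(x_\nu)\eta_\omega=\partial_f(x_\nu)\sum_i\sqrt{t_i}\,V_i(1-g_i)\eta_i+\sum_i\sqrt{t_i}\,V_i\,\partial_f(x_\nu\cdot g_i)\eta_i+o(1)$$
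in norm. By (4.2) and (4.7), the inner product of the first term with $\zeta$ has modulus at most $(2+\beta)\varepsilon\|f\|$. By (4.3) and (4.7), the second term has norm at most $2\beta\varepsilon\|f\|$. This proves (4.6).

Now suppose, for a contradiction, that each $\mathcal D_\varepsilon$ contains an $A$-central state $\omega_\varepsilon$.

**Step 2.** *The states $\omega_\varepsilon$ converge in norm as $\varepsilon\to0$.*

Let $\eta=\eta_{\omega_\varepsilon}$. Centrality gives $\tilde a_\nu\eta=U_\nu\eta$, where $U_\nu=J_{\mathcal N}\tilde a_\nu^*J_{\mathcal N}$ is a unitary in $\mathcal N'$. So $\tilde a_\nu\eta$ is bounded, and $\omega_\varepsilon(f)=\langle\tilde a_\nu\eta,f\tilde a_\nu\eta\rangle$.

Let $f\in\mathcal B_0$ be a contraction. By (4.5) and (4.6),
$$\limsup_\nu\big|\omega_\varepsilon(f)-\langle\tilde a_\nu\eta,(f\cdot x_\nu)\eta\rangle\big|\le\delta+(3\beta+2)\varepsilon .$$
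The inner product equals $\operatorname{Tr}\big(ea_\nu^*(f\cdot x_\nu)\big)$, which does not depend on $\varepsilon$. By Kaplansky's theorem,
$$\|\omega_\varepsilon-\omega_{\varepsilon'}\|\le2\delta+(3\beta+2)(\varepsilon+\varepsilon').$$
Here $\delta$ is arbitrary and $\beta$ depends only on $\delta$, so the family is Cauchy. Its limit $\omega$ is $A$-central and lies in every $\mathcal D_\varepsilon$.

**Step 3.** *No such $\omega$ exists.*

Take $\delta=1/2$ and put $\eta=\eta_\omega$. By Step 1, the left side of (4.6) is zero for every $f\in\mathcal B_0$.

Given $\varepsilon>0$, choose an $\varepsilon$-spread state $\omega'=\sum t_i\omega_i$ with $\|\eta-\eta_{\omega'}\|\le\varepsilon$. Let $g_i\in\mathcal B_0$, $\eta_i$ and $V_i$ be associated with $\omega'$ as above. The vectors $\zeta_{i,\nu}=U_\nu V_i\eta_i$ are bounded. Since $\tilde a_\nu\eta=U_\nu\eta$, (4.2) and (4.4) give
$$\Big\|\tilde a_\nu\eta-\sum_i\sqrt{t_i}\,g_i\zeta_{i,\nu}\Big\|\le2\varepsilon .$$
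Use (4.5), then Step 1 with $f=g_i^*$, and finally (4.3):
$$\begin{aligned}
\tfrac12&\le|\langle\tilde a_\nu\eta,x_\nu\eta\rangle|+o(1)\\
&\le4\varepsilon+\Big|\sum_i\sqrt{t_i}\,\langle\zeta_{i,\nu},g_i^*x_\nu\eta\rangle\Big|+o(1)\\
&=4\varepsilon+\Big|\sum_i\sqrt{t_i}\,\langle\zeta_{i,\nu},(g_i^*\cdot x_\nu)\eta\rangle\Big|+o(1)\\
&\le4\varepsilon+\Big\|\sum_i\sqrt{t_i}\,V_i\,(g_i^*\cdot x_\nu)^*\eta_i\Big\|+o(1)\\
&\le(4+\beta)\varepsilon+o(1).
\end{aligned}$$
This fails for small $\varepsilon$. $\square$

### Nonamenability produces spread states

**Lemma 4.3.** *Let $\mathcal P\subset e\mathcal Me$ be a von Neumann subalgebra with no amenable direct summand. Let $\omega\in\mathcal S$ and $\varepsilon>0$. Then some convex combination of the states $j(u)\,\omega\,j(u)^*$, $u\in\mathcal U(\mathcal P)$, is $\varepsilon$-spread.*

*Proof.* These states lie in $\mathcal S$. Their vectors form the orbit of $\eta_\omega$ under the unitary representation $u\mapsto j(u)J_{\mathcal N}j(u)J_{\mathcal N}$ on $j(e)J_{\mathcal N}j(e)J_{\mathcal N}K$.

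A nonzero invariant vector would give a normal $\mathcal P$-central state on the injective algebra $j(e)\mathcal Nj(e)$. This would yield a conditional expectation from a corner of $\mathcal N$ onto a nonzero direct summand of $\mathcal P$, making that summand amenable. So there is no such vector, and $0$ lies in the closed convex hull of the orbit.

Fix $k\ge\varepsilon^{-2}$ and $0<\delta<\varepsilon/k$. Inner products in the positive cone are nonnegative. We can therefore choose states $\omega_1,\dots,\omega_k$ in the orbit inductively so that
$$\langle\eta_{\omega_i},\eta_{\mu_i}\rangle<\delta^2,\qquad\text{where }\mu_i=\omega_1+\dots+\omega_{i-1}.$$
Let $p_i$ be the support of $(\omega_i-\mu_i)_+$. By Powers–Størmer,
$$\omega_i(1-p_i)+\mu_i(p_i)=\tfrac12\big(\omega_i(1)+\mu_i(1)-\|\omega_i-\mu_i\|\big)<\delta^2 .$$
Put $g_i=(1-p_k)\cdots(1-p_{i+1})p_i$. A telescoping sum gives $\sum_ig_ig_i^*\le1$. Each factor of $g_i$ moves $\eta_{\omega_i}$ by less than $\delta$, so $\|(1-g_i)\eta_{\omega_i}\|\le k\delta<\varepsilon$. Thus (4.2) holds with $t_i=1/k$. $\square$

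## 5. Proof of Theorem A

### The general statement

Let $Q\subset P\subset M$ be as in the theorem. A diffuse $\sigma$-finite von Neumann algebra has a faithful normal state with diffuse centralizer [HU, Lemma 2.1]. Choose such a state on $Q$, and compose it with faithful normal expectations $M\to P\to Q$ to get a state $\psi$. Let $A$ be a diffuse abelian subalgebra of $Q$ that lies in the centralizer of $\psi$.

Identify $\mathcal M$ with $M\rtimes_{\sigma^\psi}\mathbb R$ by the canonical isomorphism, which fixes $M$ and preserves the trace. Let $\mathcal L_\psi$ be the corresponding copy of $L(\mathbb R)$. It commutes with $A$, and $\operatorname{Tr}$ is semifinite on it. The cores of $Q$ and $P$ satisfy
$$\mathcal L_\psi\subset\widetilde Q\subset\widetilde P\subset\mathcal M .$$
The algebra $\widetilde Q$ is amenable.

Suppose that $P$ is not amenable. By Takesaki duality, neither is $\widetilde P$. Choose a nonzero central projection $z_0\in\widetilde P$ such that $\widetilde Pz_0$ has no amenable direct summand. Choose a finite-trace projection $e_0\in\mathcal L_\psi$ with $e=e_0z_0\neq0$. Then $e$ commutes with $A$, and $\mathcal P=e\widetilde Pe$ has no amenable direct summand. We apply Section 4 to this $A$ and $e$.

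The algebra $(J\widetilde QJ)'$ contains $\mathcal M$ and is injective. Let $\Psi:B(L^2)\to(J\widetilde QJ)'$ be a conditional expectation. For $\xi\in L^2$, define a positive functional $\omega_\xi\in\mathcal B^*=\mathcal N_*$ by
$$\omega_\xi(f)=\langle\xi,\Psi(f)\xi\rangle\qquad(f\in\mathcal B).$$
For $y\in\mathcal M$,
$$\omega_\xi(j(y))=\langle\xi,y\xi\rangle,\qquad j(y)\,\omega_\xi\,j(y)^*=\omega_{y\xi}.\tag{5.1}$$
These identities hold on $\mathcal A$ by bimodularity of $\Psi$, and extend to $\mathcal M$ by Kaplansky's theorem. In particular $\omega_e\in\mathcal S$.

The range of $\Psi$ commutes with the right action of $\widetilde Q$. Hence
$$\omega_{\xi_1y_1+\dots+\xi_my_m}\le m\sum_{i=1}^m\|y_i\|^2\,\omega_{\xi_i}\qquad(\xi_i\in L^2,\ y_i\in\widetilde Q).\tag{5.2}$$

**Claim.** *For $\xi\in L^2(\widetilde P)$, the set $\{\omega_{a\xi}:a\in\mathcal U(A)\}$ is relatively weakly compact in $\mathcal N_*$.*

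Order intervals in $\mathcal N_*$ are weakly compact. By Grothendieck's criterion, it suffices to show that the set lies within any prescribed distance of some order interval.

The map $\xi\mapsto\omega_\xi$ is uniformly continuous on bounded sets. So, by (5.2), it suffices to prove the following property.

> For each $\delta>0$ there are $\xi_1,\dots,\xi_m\in L^2$ such that every $a\xi$, $a\in\mathcal U(A)$, is within $\delta$ of a vector $\sum_i\xi_iy_i$ with contractions $y_i\in\widetilde Q$.

The vectors $\xi$ with this property form a closed subspace. We may therefore take $\xi=xc$, where $x\in P$ is $Q$-finite and $c\in\mathcal L_\psi\cap L^2$, since such vectors are total in $L^2(\widetilde P)$.

Choose a finite-trace projection $e'\in\mathcal L_\psi$ with $\|(1-e')\xi\|_2<\delta/2$. Next choose a projection $p=p_n$ from the definition of $Q$-finiteness with $\|e'(1-p)\|_2\,\|xc\|<\delta/2$. Since $e'$ commutes with $A$,
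$$\|a\xi-e'pa\xi\|_2<\delta\qquad(a\in\mathcal U(A)).$$
We have $pQx\subset\sum_{i=1}^mb_iQ$. Apply the closed graph theorem to the induced map from $Q$ to the quotient of $Q^m$ by the kernel of $(y_i)\mapsto\sum b_iy_i$. It gives $pax=\sum_ib_iy_i(a)$, with $y_i(a)\in Q$ bounded uniformly in $a\in\mathcal U(A)$. Then
$$e'pa\xi=\sum_i(e'b_i)\,\big(y_i(a)c\big),\qquad e'b_i\in L^2,\quad y_i(a)c\in\widetilde Q .$$
After rescaling, this proves the claim.

Let $\varepsilon>0$. By Lemma 4.3 applied to $\omega_e$, and by (5.1), some convex combination $\omega$ of states $\omega_u$, $u\in\mathcal U(\mathcal P)$, is $\varepsilon$-spread. By the claim, its $\mathcal U(A)$-orbit is relatively weakly compact. The closed convex hull of this orbit is weakly compact by Krein's theorem, and it lies in $\mathcal D_\varepsilon$. By the Markov–Kakutani theorem it contains an $A$-central state.

Since $\varepsilon$ was arbitrary, this contradicts Proposition 4.2. Hence $P$ is amenable.

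### Quasi-normalizers and stable normalizers

Both $\mathcal{QN}_M(Q)$ and $s\mathcal N_M(Q)$ contain $Q$ and are closed under products and adjoints. Both are invariant under any modular group that preserves $Q$. By Takesaki's theorem, the algebras they generate are with expectation. It remains to check that their elements are $Q$-finite.

For $x\in\mathcal{QN}_M(Q)$, take $p_n=1$.

For $x\in s\mathcal N_M(Q)$, write $x=v|x|$. Then $|x|\in Q$, $vv^*\in Q$ and $v^*Qv\subset Q$. Choose partial isometries $u_i\in Q$ with $u_i^*u_i\le vv^*$ whose range projections sum to the central support $z_1$ of $vv^*$ in $Q$. Put $p_n=1-z_1+\sum_{i\le n}u_iu_i^*$. For $y\in Q$,
$$p_nyx=\sum_{i\le n}u_iv\,(v^*u_i^*yv)\,|x|\ \in\ \sum_{i\le n}u_iv\,Q .$$
So $x$ is $Q$-finite. This completes the proof of Theorem A. $\square$

**Remark 5.1.** If $M$ is diffuse, Theorem A also holds in every corner $pMp$. Add to both $Q$ and $P$ a diffuse abelian subalgebra with expectation of $(1-p)M(1-p)$, and apply the general statement.
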